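\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\U{{\mathcal U}}
\def\F{{\mathcal F}}
\def\B{{\mathcal B}}
\def\d{{\rm d}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\ol{\overline}

\title{Zeros and strong asymptotics of planar orthogonal polynomials with any number of point charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P_n$ be the orthogonal polynomials for the measure
\[
\prod_{l=1}^\nu|z-a_l|^{2Nc_l}\,e^{-N|z|^2}\,\d A(z)
\]
on the plane, with $n/N\to t$. The number, positions and strengths of the charges are arbitrary, and so is $t$.

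If the droplet has no holes, or if the exponents $Nc_l$ are integers, we prove that the zero counting measures converge to a measure carried by finitely many analytic arcs. On the droplet its potential is given by a mountain-pass formula. For a regular droplet bounded by a Jordan curve we obtain strong asymptotics at every point of the plane.

The hypothesis of the first result cannot be dropped: we construct a droplet with a hole for which the zero counting measures do not converge.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns polynomials orthogonal with respect to a Gaussian weight with point charges. Fix a set $A=\{a_1,\dots,a_\nu\}\subset\C$, $\nu\ge1$, and strengths $c_l>0$. Let $P_n=P_{n,N}$ be the monic polynomials with
\begin{equation}
\int_\C P_n\ol{P_k}\,|W|^2e^{-N|z|^2}\d A=h_n\delta_{nk},\qquad W(z)=\prod_{l=1}^\nu(z-a_l)^{m_l}.
\end{equation}
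We let $N\to\infty$ with $n/N\to t>0$ and $m_l/N\to c_l$. When $m_l=Nc_l$ the weight is $e^{-NQ}$, where
\begin{equation}\label{Q}
Q(z)=|z|^2-2\sum_l c_l\log|z-a_l|.
\end{equation}
These polynomials make up the correlation kernel of the normal matrix model. Its eigenvalues fill a compact set $K$ of area $\pi t$, the \emph{droplet}. For a suitable constant $\ell$, the effective potential
\begin{equation}
\U(z):=Q(z)-\frac2\pi\int_K\log|z-w|\,\d A(w)+\ell
\end{equation}
is nonnegative and vanishes on $K$ \cite{ST}.

The zeros of $P_n$ are expected to accumulate on a system of curves, the \emph{mother body}. See Elbau \cite{El}, and the conjecture of Berezin, Kuijlaars and Parra \cite{BKP}, which explicitly includes the potentials \eqref{Q}. For $\nu=1$, Balogh, Bertola, Lee and McLaughlin \cite{BBLM} found the mother body and the strong asymptotics in the whole plane, using a $2\times2$ Riemann--Hilbert problem.

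For $\nu\ge2$ there are larger Riemann--Hilbert problems \cite{LY19,BKP}. Lee and Yang \cite{LY23} analysed one of them for bounded exponents $m_l$. For exponents of order $N$, the only case known to us is that of Kieburg, Kuijlaars and Lahiry \cite{KKL}: two equal charges placed symmetrically, with integer exponents, in a range where the mother body is an interval. Related results exist for a spherical model \cite{BFKL} and for modified polynomials in the cubic model \cite{BK,BS}.

For general potentials with a smooth Jordan droplet, Hedenmalm and Wennman \cite{HW} found the asymptotics outside $K$ and in a thin boundary layer. Byun, Yang and Yoo \cite{BYY} showed that such exterior expansions are unchanged when a hole is filled. These results do not reach the mother body.

\paragraph{Definition of the lakes and the related objects:}
Let $\Omega=\C\setminus K$, and let $S(z)=\bar z-\partial\U(z)$ be the Schwarz function. Group the components of $\Omega$ into \emph{clusters}, putting two components together when their closures meet. Let $\Omega_0$ be the unbounded cluster. The other clusters $\Omega_1,\dots,\Omega_J$ are the \emph{holes}. Put $\U_j=\U\,{\bf 1}_{\Omega_j}$ and
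\begin{equation}
H^j_z(w):=|w-z|^2-\U_j(w).
\end{equation}
The points $w\in\Omega_j$ with $S(w)=\bar z$ are the \emph{saddles} of $H^j_z$. A saddle is \emph{simple} if $S'(w)\ne0$. For $z\notin\ol{\Omega_j}$ the point $w=z$ is a local minimum of $H^j_z$, and we define the mountain-pass value
\begin{equation}\label{Ej}
E_j(z):=\inf_\gamma\ \max_{w\in\gamma}H^j_z(w),
\end{equation}
where $\gamma$ runs over the paths from $z$ to the set $\{H^j_z<0\}$. The \emph{lake} of $z$ is the component of $\{H^j_z<E_j(z)\}$ containing $z$. The saddles on its boundary are its \emph{passes}.

If there are holes we need one constant for each. Choose smoothly bounded neighbourhoods $O_j$ of $\ol{\Omega_j}$ with disjoint closures, and let $\gamma_j=\partial(\C\setminus O_j)$. For $j\neq k$ set
\begin{equation}
\Xi_{jk}(w,v):=|w-v|^2-\U_j(w)-\U_k(v),\qquad d_{jk}:=\sup_\Gamma\ \min_\Gamma\Xi_{jk}\in(0,\infty],
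\end{equation}
where $\Gamma$ runs over the $2$-cycles homologous to $\gamma_j\times\gamma_k$ in $\{\Xi_{jk}>0\}\subset\C^2$. Let $L_j\in[0,\infty]$ be the distance from $0$ to $j$ in the complete graph on $\{0,\dots,J\}$ with edge lengths $d_{jk}$. In particular $L_0=0$.

\paragraph{Summary of results:}

\begin{theorem}[Zeros]\label{thm1}
Assume that $J=0$, or that all $m_l$ are integers. Then
\[
-\frac1N\log\Big(h_n^{-1}|P_nW|^2e^{-N|z|^2}\Big)
\]
converges in $L^1_{\rm loc}(\C)$ to a function $E$, and almost everywhere
\begin{equation}\label{E}
E=\U\ \text{ in }\Omega_0,\qquad E=\min_{0\le j\le J}(L_j+E_j)\ \text{ in }K.
\end{equation}
At almost every point $z$ of a hole $\Omega_j$, $E(z)$ is either $L_j+\U(z)$ or a smaller number $L_k+H^k_z(v)$, with $k\ne j$ and $v$ a saddle. The choice is made by the topological rule of Section \ref{sec-end}.

The normalized zero counting measures of $P_n$ converge weakly to
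\[
\mu_0=\frac1{4\pi t}\Delta(Q-E).
\]
This probability measure is supported on finitely many analytic arcs in $\C\setminus\Omega_0$. In $\Omega_0$ it has the same logarithmic potential as $\frac1{\pi t}{\bf 1}_K\d A$.
\end{theorem}

No regularity is assumed here. The droplet may be disconnected, and it may have cusps and double points.

For the next theorem let $F(z)=z/\rho+O(1)$, $\rho>0$, map $\Omega$ conformally onto the exterior of the unit disk, and let $g(z)=\frac1{\pi t}\int_K\log(z-w)\,\d A(w)$. Both are continued analytically across $\partial K$.

\begin{theorem}[Strong asymptotics]\label{thm2}
Let $n=Nt$ and $m_l=Nc_l$, not necessarily integers. Suppose that $\partial K$ is a regular analytic Jordan curve and that $\U>0$ in $\Omega$. Then
\begin{equation}\label{ext}
P_n(z)=\big(1+O(N^{-1})\big)\sqrt{\rho F'(z)}\,e^{ng(z)}
\end{equation}
uniformly on a fixed neighbourhood of $\ol\Omega\cup\{\infty\}$.

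Let $z_0$ be an interior point of $K$ whose passes $w_1,\dots,w_s$ are simple. Let $w_i(z)$ be the solution of $S(w)=\bar z$ near $w_i$. Uniformly for $z$ near $z_0$,
\begin{equation}\label{int}
\ol{P_n(z)}=\sum_{i=1}^s\big(1+O(N^{-1})\big)\frac{{\mathcal A}(z,w_i(z))}{\sqrt{S'(w_i(z))}},\qquad
{\mathcal A}(z,w):=\frac{\sqrt{\rho F'(w)}}{{\rm i}F(w)}\,\frac{e^{N(\bar zw+\ell)-ng(w)}}{W(w)\ol{W(z)}}.
\end{equation}
Here $W$ is any branch near the closed lake of $z_0$, and $1/\sqrt{S'}$ points along the positively oriented contour of Lemma \ref{lake}.

At every interior point $z_0$, with simple passes or not, there is $\delta>0$ such that for $z$ near $z_0$
\begin{equation}\label{int2}
\ol{P_n(z)}=\sqrt{\frac N{2\pi}}\sum_{i=1}^s\int_{\tau_i}{\mathcal A}(z,w)\big(1+O(N^{-1})\big)\,\d w+O\big(e^{N(Q(z_0)+\ell-E_0(z_0)-\delta)/2}\big).
\end{equation}
The $\tau_i$ are short arcs of that contour through the passes, and the $O(N^{-1})$ term is holomorphic in $w$.
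\end{theorem}

\begin{theorem}[Non-convergence]\label{thm3}
There are points $a_l$ and rational $c_l>0$ such that, for $N=n$ and $m_l=nc_l$, the normalized zero counting measures of $P_{n,n}$ have no weak limit.
\end{theorem}

\begin{remark}
For $J=0$ the zeros accumulate where the lake has two passes $w_1,w_2$. The density there is $|w_1-w_2|/(2\pi t)$ per unit length, because $\nabla_zH_z(w_i(z))=2(z-w_i)$.

If $\Omega_j$ and $\Omega_k$ are disks in $\widehat\C$, a finite $d_{jk}$ is the value of $\Xi_{jk}$ at the pair of points symmetric in both circles (Lemma \ref{PS}). For $\nu=1$ these are the points $\beta$ and $b$ of the post-critical case in \cite{BBLM}.
\end{remark}

\begin{remark}
Under its hypothesis, Theorem \ref{thm1} proves the conjecture of \cite{BKP} for \eqref{Q}, in the sense of the limiting distribution. Theorem \ref{thm3} shows that in general there is no single limiting measure. It does not exclude that each subsequential limit lives on curves. We do not obtain strong asymptotics for droplets that have holes, several components or singular boundary points, and we do not treat double scaling limits.
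\end{remark}

\paragraph{Strategy of the proofs:}
We use no Riemann--Hilbert problem. Section \ref{sec2} describes the lakes. Section \ref{sec3} writes $\ol{P_n(z)}$ as the integral of a closed, non-holomorphic $1$-form around $z$. The form involves the Cauchy potential of Its and Takhtajan \cite{IT} (see also \cite{He}), and it obeys a bound in the whole plane that is sharp at the passes. Section \ref{sec4} treats the case without holes. Section \ref{sec5} measures the interaction of two clusters by a closed $2$-form. Theorem \ref{thm3} is proved in Section \ref{sec6}.

Several ideas have precedents. The decomposition \eqref{dec} is a Hilbert space version of the type I problem of \cite{BKP}. The $L_j$ are analogues of the constants that Lee and Yang \cite{LY23} determine along chains of charges. H\"agg and Shapiro \cite{HS} select saddles by a separating contour in a different problem, on derivatives of powers of a polynomial. Lemma \ref{laplace} is a form of complex Fourier inversion, as in \cite{Sj}. Zeros that depend on the distance of a parameter from an integer occur in \cite{KM,LY17}.

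\section{The droplet and its saddle points}\label{sec2}

We use the following facts from \cite{LM,Sa,Gu}.
\begin{itemize}
\item[(i)] $\Omega$ has finitely many components, each a quadrature domain. The function $S$ is continuous off $A$ and equals $\bar z$ on $K$. It is meromorphic in $\Omega$, with principal parts $c_l/(z-a_l)$, and $S=T/z+O(z^{-2})$ at infinity, where $T=t+\sum c_l$.
\item[(ii)] The functions $z$ and $S$ extend meromorphically to the Schottky double of each component. The equation $S(z)=\bar z$ has finitely many solutions in $\Omega$, so $\U$ has finitely many zeros there.
\item[(iii)] Apart from finitely many cusps and double points, $\partial K$ is a regular analytic curve with $K$ on one side. At a regular point $S$ continues analytically, $|S'|=1$, and $\U=2\dist(\cdot,K)^2+O(\dist^3)$. Two components of $\Omega$ can touch only at a double point, and then each contains a disk with that point on its boundary.
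\end{itemize}
By the maximum principle, every bounded component contains a charge.

We allow one more index, $j=*$, with $\Omega_*=\Omega$. Put
\[
A_j=A\cap\Omega_j,\qquad u_j(w)=\tfrac12\big(|w|^2-\U_j(w)\big),\qquad u=u_*.
\]
The function $u_j$ is subharmonic in $\C$ and $C^1$ off $A_j$. Its gradient $\sigma_j$ equals $\ol S$ in $\Omega_j$ and is the identity elsewhere. Locally in $\Omega\setminus A$ we have $u=\Re\Phi$ with $\Phi'=S$. Since
\begin{equation}
H^j_z(w)=|z|^2-2\Re(\bar zw)+2u_j(w),\qquad \nabla H^j_z=2(\sigma_j-z),
\end{equation}
$H^j_z$ is subharmonic. Its critical points $w\ne z$ are saddles, and $\U(w)>0$ at each of them. Its gradient is bounded away from zero near infinity, unless $z=0$ and $\Omega_j$ is unbounded, in which case $H^j_z\to+\infty$.

For $z\notin\ol{\Omega_j}$ we have $E_j(z)\ge\dist(z,\Omega_j)^2>0$. Moreover $E_j(z)<\infty$, unless $z=0$ and $A_j=\emptyset$.

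\begin{lemma}\label{lake}
Let $z\notin\ol{\Omega_j}$ and $E_j(z)<\infty$. The lake of $z$ has at least one pass. There is a Jordan curve around the lake whose closed interior misses $A_j$ and on which $H^j_z>E_j(z)$, except at the passes. Near each pass it follows the two steepest ascent arcs adjacent to the lake.
\end{lemma}
\begin{proof}
Write $H=H^j_z$ and let $\Lambda$ be the lake. By \eqref{Ej}, $H\ge0$ on $\ol\Lambda$, so $\ol\Lambda$ misses $A_j$. The lake is bounded: either $H\to+\infty$ at infinity, or steepest descent from a distant point of $\Lambda$ would reach $\{H<0\}$ within $\Lambda$.

By the maximum principle, $H<E_j(z)$ inside every Jordan curve contained in $\ol\Lambda$. So $\Lambda$ is simply connected. It occupies only one descending sector at each pass, since otherwise such a curve would enclose an ascending sector. Hence $\partial\Lambda$ is a Jordan curve.

Push this curve slightly outward, keeping the passes fixed. This gives the required contour. If there were no pass, every path in \eqref{Ej} would cross a fixed curve on which $H>E_j(z)$, which is impossible.
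\end{proof}

\begin{lemma}\label{near}
If $z\in{\rm int}\,K$ is close to a regular point of $\partial\Omega_j$, its lake has a single pass $w(z)$, which is simple, and $w(z)-z\to0$ as $z\to\partial\Omega_j$. In particular $|z|^2-E_j(z)$ is harmonic there.
\end{lemma}
\begin{proof}
Let $\epsilon=\dist(z,\Omega_j)$. Use coordinates $x+{\rm i}y$ centred at the nearest boundary point, scaled by $\epsilon$, with $z$ at $-1$. By (iii), $\epsilon^{-2}H^j_z$ tends in $C^1_{\rm loc}$ to
\[
(x+1)^2+y^2-2\max(x,0)^2 .
\]
This function has a bounded lake with one pass, at $1$, and is negative further along the real axis. So the lake of $z$ has diameter $O(\epsilon)$. On that scale $S$ is injective and $S'\neq0$.
\end{proof}

Given constants $L_j$, we call \emph{branches} the functions $L_j+H^j_z(w(z))$, with $w(z)$ a saddle, and the functions $L_j+\U(z)$ for $z\in\Omega_j$. Indices with $L_j=\infty$ are omitted. Different saddles give branches with different gradients.

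\begin{lemma}\label{branches}
There is a finite union $\B\supset A\cup\{0\}$ of analytic arcs with the following properties. Off $\B$ all saddles are simple, and locally any two branches are either identical or nowhere equal. If $U$ is subharmonic and $|z|^2-2U$ equals some branch at almost every point, then $U$ is harmonic off $\B$.
\end{lemma}
\begin{proof}
On the double of a component, $\Re\int S\,\d z$ is single-valued. Indeed it equals $u$ on the front side and $\frac12(|z|^2-H^j_z(w))$ at the mirror image of $w$, where $z=\ol{S(w)}$, and these agree on the boundary. So the branches are the values of $L_j+|z|^2-2\Re\int S\,\d z$ at the points above $z$.

The difference of two branches is therefore the real part of an abelian integral on a compact Riemann surface, a component of a fibre product of doubles. Its zero set is the whole surface or a finite union of analytic arcs. Let $\B$ contain the projections of these arcs, the critical values of $z$, and $A\cup\{0\}$.

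On a disk missing $\B$ the distinct branches are strictly ordered. As $U\in W^{1,1}_{\rm loc}$, it cannot jump from one to another.
\end{proof}

\begin{lemma}\label{morse}
Let $z\notin\B$ and $H=H^j_z$. Let $C$ be a $1$-chain in $\C\setminus A_j$, and $\lambda$ a regular value with $H>\lambda$ on $\partial C$. Let $Y$ be the union of the components of $\{\min_CH\le H\le\lambda\}$ that meet $C$, and suppose $z\notin Y$. By a homology supported near $Y$, the chain $C$ can be changed into one of the following:
\begin{itemize}
\item[(a)] a chain on which $H>\lambda$;
\item[(b)] $r\tau+C'$, where $r\neq0$ is an integer, $\tau$ is a short steepest ascent arc through a saddle $w\in Y$, and $H>H(w)$ on $C'$.
\end{itemize}
\end{lemma}
\begin{proof}
Take the supremum of $\min H$ over the chains so obtained. The Palais--Smale condition holds. If (a) fails, the supremum is thus a critical value below $\lambda$, by the deformation lemma \cite[Ch.~II]{St}. There is one saddle at that level, and the Morse lemma gives the form (b). If $r$ were zero, the level could be raised.
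\end{proof}

\section{The orthogonal polynomial as a contour integral}\label{sec3}

Write $\langle f_1,f_2\rangle=\int f_1\ol{f_2}\,e^{-N|z|^2}\d A$ and $\psi=WP_n/\sqrt{h_n}$, so that $\|\psi\|=1$. For non-integer exponents $\psi$ is multivalued, but $|\psi|$ is not. Whenever $\log|f|$ is subharmonic, the mean value inequality gives
\begin{equation}\label{fock}
|f(w)|\le\sqrt N\,\|f\|\,e^{N|w|^2/2}.
\end{equation}

Let $W_j=\prod_{a_l\in A_j}(z-a_l)^{m_l}$. Let $\F_j$ be the space of functions $W_jq$ of finite norm with $q$ entire. If $\Omega_j$ is unbounded, we require in addition that $q$ be a polynomial of degree less than $n+\sum_{a_l\notin A_j}m_l$. We consider a function $\eta\perp\F_j$ in two situations:
\begin{itemize}
\item $j=*$ and $\eta=\psi$, with arbitrary exponents;
\item $0\le j\le J$, the exponents are integers, and $\eta$ lies in the orthogonal complement $V_j$ of $\F_j$ in the Fock space of entire functions.
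\end{itemize}
Define the \emph{potential} $\chi$ of $\eta$ by
\begin{equation}\label{chi}
f(w)\chi(w)=\frac1\pi\int_\C\frac{f(\zeta)\ol{\eta(\zeta)}e^{-N|\zeta|^2}}{w-\zeta}\,\d A(\zeta),\qquad f\in\F_j.
\end{equation}
The result does not depend on $f=W_jq$, because $W_j(\zeta)\frac{q(\zeta)-q(w)}{\zeta-w}$ belongs to $\F_j$. For $j=*$ we may also take $f=\psi$, for the same reason. Off $A_j$ we have
\[
\beta:=\bar\partial\chi=\ol\eta\,e^{-N|w|^2}.
\]

\begin{lemma}\label{apriori}
Locally uniformly off $A_j$,
\[
\sup_{f\in\F_j}\frac{|f(w)|}{\|f\|}=e^{Nu_j(w)+o(N)},\qquad|\psi|\le e^{Nu+o(N)}.
\]
\end{lemma}
This is standard, and a proof is in Appendix \ref{appA}. By \eqref{fock} and the Cauchy--Schwarz inequality, the right side of \eqref{chi} is $O(N\|f\|\|\eta\|)$. Choosing the best $f$, we get
\begin{equation}\label{chibound}
|\chi|\le\|\eta\|\,e^{-Nu_j+o(N)},\qquad|\beta|\le\sqrt N\,\|\eta\|\,e^{-Nu_j-N\U_j/2}.
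\end{equation}

The following identity is the basis of the paper.

\begin{prop}\label{contour}
The form
\begin{equation}
\omega_z[\eta]:=e^{N\bar zw}\Big(\chi(w)\,\d w+\frac{\beta(w)}{N(\bar z-\bar w)}\,\d\bar w\Big)
\end{equation}
is closed off $A_j\cup\{z\}$, and locally uniformly there
\begin{equation}\label{ombound}
|\omega_z|\le\|\eta\|\,e^{N(|z|^2-H^j_z(w))/2+o(N)}.
\end{equation}
If $D\ni z$ is a bounded domain with piecewise smooth boundary, $\ol D\cap A_j=\emptyset$, and $W_j$ has a branch on $\ol D$, then
\begin{equation}\label{main}
\ol{\eta(z)}=\frac N{2\pi{\rm i}}\oint_{\partial D}\omega_z[\eta].
\end{equation}
\end{prop}
\begin{proof}
Since $\partial\beta=-N\bar w\beta$, both $\bar\partial$ of the coefficient of $\d w$ and $\partial$ of the coefficient of $\d\bar w$ equal $e^{N\bar zw}\beta$. So the form is closed. Its integral over a small circle about $z$ tends to $\frac{2\pi{\rm i}}Ne^{N|z|^2}\beta(z)=\frac{2\pi{\rm i}}N\ol{\eta(z)}$. The bound follows from \eqref{chibound}.
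\end{proof}

\paragraph{Flat sequences:}
We call a sequence $b=b_N$ of functions on a domain
\begin{itemize}
\item \emph{tame} if $|b|\le e^{o(N)}$ locally uniformly;
\item \emph{negligible} if on each compact set $|b|\le e^{-\delta N}$ for some $\delta>0$ and all large $N$;
\item \emph{flat} if it is tame and no subsequence is negligible.
\end{itemize}
Suppose that $b$ is tame and that, locally and up to a unimodular factor, it is a holomorphic function plus a negligible one. By the two-constants theorem, if $b$ is negligible near one point then it is negligible on the whole domain. If $\log|b|$ is subharmonic, $b$ is flat exactly when $\frac1N\log|b|\to0$ in $L^1_{\rm loc}$.

If $\|\eta\|$ is tame, this applies to $\chi e^{Nu}$ in $\{\U_j>0\}\setminus A$. Indeed, on a small disk $\chi$ differs from a holomorphic function by the Cauchy transform of $\beta$, and \eqref{chibound} makes that negligible. ``Flat in a component of $\Omega$'' will mean flat there after removing the charges and the zeros of $\U$.

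A flat amplitude may have many zeros, so we need the following substitute for the saddle point method. It is proved in Appendix \ref{appB}.

\begin{lemma}\label{laplace}
Let $\phi$ be holomorphic near $w_0$, with $\phi''(w_0)\ne0$ and $\zeta_0=\phi'(w_0)$. Put $\phi^*(\zeta)=\zeta w-\phi(w)$, where $\phi'(w)=\zeta$. Let $\tau$ be a short steepest ascent arc of $\Re(\phi(w)-\zeta_0w)$ through $w_0$. If $b$ is holomorphic and tame near $\tau$, then
\[
\tilde b(\zeta)=e^{-N\phi^*(\zeta)}\int_\tau e^{N(\zeta w-\phi(w))}b(w)\,\d w
\]
is tame near $\zeta_0$. If $b$ is flat, or negligible, then so is $\tilde b$.
\end{lemma}

Take $\phi=\Phi$ and $\zeta=\bar z$, so that $2\Re\phi^*=|z|^2-H^j_z(w(z))$. If $\|\eta\|$ is tame and $\tau$ passes through a simple saddle $w(z_0)\neq z_0$, we obtain, for $z$ near $z_0$,
\begin{equation}\label{saddle}
\int_\tau\omega_z[\eta]=e^{N(|z|^2-H^j_z(w(z)))/2}\,b(z),
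\end{equation}
where $b$ is tame, and is flat or negligible whenever $\chi e^{Nu}$ is so near the saddle.

Now let $z_0\notin\ol{\Omega_j}$ have a single pass, and let it be simple. Use the contour of Lemma \ref{lake} in \eqref{main}. By \eqref{ombound} only $\tau$ contributes, so near $z_0$
\begin{equation}\label{onepass}
\eta(z)=e^{N(|z|^2-H^j_z(w(z)))/2}\,b(z),\qquad H^j_{z_0}(w(z_0))=E_j(z_0),
\end{equation}
with $b$ having the same three properties.

\section{The case without holes: $J=0$}\label{sec4}

\subsection{The zeros}

The first two lemmas will also be used when there are holes.

\begin{lemma}\label{outer}
For any $J$ and any exponents, let $\chi$ be the potential of $\psi$. Then $\psi e^{-Nu}$ and $\chi e^{Nu}$ are flat in the unbounded component of $\Omega$.
\end{lemma}
\begin{proof}
Both are tame. By Stokes' theorem,
\[
\frac1{2{\rm i}}\oint_{|w|=R}\psi\chi\,\d w=\int_{|w|<R}|\psi|^2e^{-N|w|^2}\d A.
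\]
For large fixed $R$ the right side tends to $1$, since $|\psi(w)|\le(2+|w|)^{CN}$ by \eqref{fock} and the bound on the degree. So neither factor has a subsequence that is negligible on the circle.
\end{proof}

\begin{lemma}\label{hopf}
Let $\Omega_j$ be a cluster, and let $\eta\perp\F_j$ have tame norm and potential $\chi$. Let $G$ be defined outside finitely many small disjoint closed disks in $\Omega_j$, with $\log|G|$ subharmonic. Suppose that
\begin{itemize}
\item[(a)] $Ge^{-Nu_j}$ is tame off $A_j$, and flat in one component of $\Omega_j$;
\item[(b)] $(\eta-G)e^{-N|z|^2/2}$ is negligible near $\partial\Omega_j$.
\end{itemize}
Then $Ge^{-Nu}$ and $\chi e^{Nu}$ are flat in every component of $\Omega_j$.
\end{lemma}
\begin{proof}
Let $V\le u_j$ be a subharmonic limit of $\frac1N\log|G|$ along a subsequence. Suppose $V=u_j$ in a component $\Omega'$, and let $z_0\in\partial\Omega'$. By upper semicontinuity $V(z_0)=u_j(z_0)$. As $u_j$ is $C^1$, the mean value inequality at $z_0$ excludes the following:
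\begin{equation}\label{excl}
V\le u_j-c\dist(\cdot,\partial B)\ \text{ in a disk $B$ with }z_0\in\partial B,\qquad c>0.
\end{equation}

Let another component touch $\Omega'$ at $z_0$. There $V-u_j$ is subharmonic, so it is either zero or negative. If it were negative, fact (iii) and Hopf's lemma would give \eqref{excl}. Hence $V=u_j$ in the whole cluster.

Suppose now that $\chi e^{Nu}$ is negligible in a component $\Omega'$ along a subsequence. Take a small disk $B\subset K$ tangent to $\partial\Omega'$ at a regular point. By Lemma \ref{near} and \eqref{onepass}, any limit of $\frac1N\log|\eta|$ is strictly less than the harmonic function $\frac12(|z|^2-E_j)$ in $B$. By Hopf's lemma it is at most $\frac12|z|^2-c\dist(\cdot,\partial B)$. With (b) this gives \eqref{excl}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} for $J=0$]
Here $\Omega_*=\Omega_0$. By Lemmas \ref{outer} and \ref{hopf} with $G=\eta=\psi$, both $\psi e^{-Nu}$ and $\chi e^{Nu}$ are flat in every component of $\Omega$. The functions $\frac1N\log|\psi|$ are subharmonic and locally bounded above, so they are precompact in $L^1_{\rm loc}$. Every limit $U$ equals $u$ in $\Omega$.

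A point $z_0\in{\rm int}\,K\setminus\B$ has a single pass, because different saddles have different values. By \eqref{onepass}, $U(z_0)=\frac12(|z_0|^2-E_0(z_0))$. So the limit is unique, and $E=|z|^2-2U$ satisfies \eqref{E}.

It follows that $\frac1N\log(|P_n|^2/h_n)\to Q-E$ in $L^1_{\rm loc}$. Applying the Laplacian gives vague convergence of the counting measures to $\mu_0$. In $\Omega_0$ we have $Q-E=\frac2\pi\int_K\log|z-w|\,\d A-\ell$. Hence $\mu_0$ is a probability measure on $\C\setminus\Omega_0$ with the stated potential, and the convergence is weak. By Lemma \ref{branches} its support lies in $\B$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

The main theorem of \cite{HW} applies to a $C^2$ potential that is real-analytic and strictly subharmonic near the droplet, when the droplet equals the coincidence set and is bounded by a smooth Jordan curve. In our notation it gives \eqref{ext} uniformly for $\dist(z,\Omega)\le C\sqrt{\log N/N}$, for any $C$, together with
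\begin{equation}\label{hn}
h_n=\big(1+O(N^{-1})\big)\,2\pi\sqrt{\frac\pi{2N}}\,\rho\,e^{N\ell}.
\end{equation}

The singularities of $Q$ are harmless. In small disks around $A$, replace $Q$ by a smooth function between $Q-\U+1$ and $Q$. The droplet does not change. By the Bernstein--Walsh bound of Appendix \ref{appA}, the norms of polynomials of degree at most $n$ change by a factor $1+O(e^{-N/2})$. So the orthonormal polynomial changes by a polynomial of exponentially small norm, and the same bound absorbs this into the error terms.

In the boundary layer we therefore have
\[
|\psi|^2e^{-N|z|^2}=\big(1+O(N^{-1})\big)\frac{|F'|}{2\pi}\sqrt{\frac{2N}\pi}\,e^{-N(2x^2+O(x^3))},
\]
where $x$ is the signed distance to $\partial K$ and the exponent is real-analytic. By Laplace's method, this density integrates smooth functions like the harmonic measure $\frac1{2\pi}|F'||\d z|$, up to $O(N^{-1})$. In particular the mass outside the layer is $O(N^{-1})$, and by Lemma \ref{apriori} the density is exponentially small on compact subsets of $\Omega\setminus A$. Thus \eqref{chi} with $f=\psi$ gives
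\[
\psi(w)\chi(w)=\big(1+O(N^{-1})\big)\frac{F'(w)}{\pi F(w)}
\]
locally uniformly in $\Omega\setminus A$. Together with \eqref{ext} and \eqref{hn}, this determines $\chi$ near the passes.

Insert the result in \eqref{main}, with the contour of Lemma \ref{lake} for $z_0$. The part of the contour outside the arcs $\tau_i$, the $\d\bar w$ term, and the non-holomorphic part of $\chi$ all go into the exponentially small error. This is \eqref{int2}. The phase has derivative $\bar z-S(w)$, so at simple passes the classical saddle point method gives \eqref{int}.

It remains to extend \eqref{ext} to a fixed neighbourhood. By Lemma \ref{near}, just inside $\partial K$ the sum \eqref{int} has one term. Its leading part is antiholomorphic in $z$ and continues across $\partial K$. On $\partial K$ we have
\[
w(z)=z,\qquad 1/\sqrt{S'}={\rm i}F|F'|/F',\qquad Q+\ell=2t\Re g,
\]
so the leading part equals the conjugate of $\sqrt{\rho F'}e^{ng}$ there, and hence nearby. Thus \eqref{ext} holds on a fixed curve slightly inside $K$. By the maximum principle it holds everywhere outside that curve. \qed

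\section{The case with holes: $J\ge1$}\label{sec5}

In this section the exponents are integers. Let $\Pi_j$ be the orthogonal projection onto $V_j$. For $j\ge1$ the space $V_j$ is finite-dimensional and $\psi\in\F_j$. Since $\psi$ is orthogonal to $\F_*=\bigcap_j\F_j$, we can write
\begin{equation}\label{dec}
\psi=\sum_{j=0}^J\psi_j,\qquad\psi_j\in V_j,\qquad\psi_j=-\sum_{k\ne j}\Pi_j\psi_k\quad(j\ge1).
\end{equation}
Let $\chi_j$ be the potential of $\psi_j$. We will show that $\psi_j$ has size $e^{-NL_j/2}$.

\subsection{A closed $2$-form}

Fix $j\ge1$ and $k\ne j$, and write $\Xi=\Xi_{jk}$. On $\{\Xi>0\}$ we have $w\ne v$, $w\notin A_j$ and $v\notin A_k$. For $\eta\in V_j$ and $\eta'\in V_k$, with potentials $\chi$ and $\chi'$, define
\[
\Theta[\eta,\eta']:=\chi(w)\,\d w\wedge\ol{\omega_w[\eta'](v)}+e^{Nw\bar v}\beta(w)\,\d\bar w\wedge\Big(\frac{\ol{\chi'(v)}\,\d\bar v}{N(\bar v-\bar w)}+\kappa\,\ol{\beta'(v)}\,\d v\Big),
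\]
where
\[
\kappa=-\frac1N\int_0^\infty\frac{e^{-x}\,\d x}{x+N|w-v|^2}.
\]

\begin{lemma}\label{theta}
On $\{\Xi>0\}$ the form $\Theta$ is closed, and $|\Theta|\le\|\eta\|\|\eta'\|e^{-N\Xi/2+o(N)}$ locally uniformly. Moreover
\begin{equation}\label{pair}
\langle\eta',\eta\rangle=\frac N{4\pi}\int_{\gamma_j\times\gamma_k}\Theta[\eta,\eta'].
\end{equation}
\end{lemma}
\begin{proof}
The coefficients of $\d w$ and of $\d\bar v$ are closed in the other variable by Proposition \ref{contour}. Those of $\d v$ and of $\d\bar w$ are closed because
\[
\partial_w\kappa+N(\bar v-\bar w)\kappa=\frac1{N(w-v)},\qquad\bar\partial_v\kappa+N(w-v)\kappa=\frac1{N(\bar v-\bar w)}.
\]
The bound follows from \eqref{chibound}.

For $w\in\ol{O_j}$, formula \eqref{main} for $\eta'$ holds with the contour $\gamma_k$. When $k\ge1$, large circles contribute nothing, since \eqref{chi} with $f(\zeta)=W_k(\zeta)e^{N\bar w\zeta}$ gives $e^{N\bar wv}\chi'(v)=O(v^{-2})$. So integrating $\Theta$ over $v\in\gamma_k$ leaves a closed form
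\[
-\tfrac{2\pi{\rm i}}N\,\eta'\chi\,\d w+(\text{bounded})\,\d\bar w
\]
on $\ol{O_j}\setminus A_j$. Its integral over $\gamma_j$ is $-\frac{4\pi^2}N\sum_{A_j}{\rm res}(\eta'\chi)$, where residues are limits over shrinking circles. They exist because $\chi$ is a meromorphic function plus a continuous one.

On the other hand, $\langle f,\eta\rangle=-\pi\sum_{A_j}{\rm res}(f\chi)$ for every $f$ in the Fock space. For polynomials this is Stokes' theorem, as $f\chi=O(w^{-2})$ by \eqref{chi}. The general case follows by continuity.
\end{proof}

We may replace $\gamma_j\times\gamma_k$ in \eqref{pair} by any homologous cycle. Hence
\[
\|\Pi_j\Pi_k\|\le e^{-Nd_{jk}/2+o(N)}.
\]
So the $V_j$ are asymptotically orthogonal, and $\|\psi_j\|\le2$ for large $N$. The numbers $\lambda_j'=\liminf\big(-\frac2N\log\|\psi_j\|\big)$ are nonnegative. By \eqref{dec} they satisfy $\lambda_j'\ge\min_{k\ne j}(\lambda_k'+d_{jk})$ for $j\ge1$. Following the minimizing indices down to $0$ gives
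\begin{equation}\label{upper}
\|\psi_j\|\le e^{-NL_j/2+o(N)}.
\end{equation}
If $L_j=\infty$, this means that $\psi_j$ is smaller than every exponential. We drop such terms below.

\paragraph{Reproducing kernels:}
Let ${\bf k}^j_z$ be the reproducing kernel of $\F_j$. Define its potential $\chi_z$ by \eqref{chi}, with $\eta={\bf k}^j_z$ and with $\frac{f(z)}{\pi(z-w)}$ added to the right side. By the reproducing property, this is again independent of $f$. The function $\chi_z(w)-\frac1{\pi(z-w)}$ is entire in $z$. As for \eqref{chibound},
\begin{equation}\label{chiz}
|\chi_z(w)|\le e^{N(u_j(z)-u_j(w))+o(N)}\big(1+|z-w|^{-1}\big).
\end{equation}
So $\Theta[{\bf k}^j_z,\eta']$ is defined and closed off $\{w=z\}$. For $z\in\Omega_j\setminus A$ the proof of \eqref{pair} applies, with one more pole at $z$.

The same construction for the kernel ${\bf k}_z$ of the whole Fock space gives \eqref{chiz} with $u_j$ replaced by $|\cdot|^2/2$. The difference of the two potentials is the potential of ${\bf k}^j_z-{\bf k}_z\in V_j$. By \eqref{dec},
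\begin{equation}\label{kern}
\psi(z)=\sum_{k\ne j}\langle\psi_k,{\bf k}^j_z\rangle,\qquad\psi_j(z)=\sum_{k\ne j}\langle\psi_k,{\bf k}^j_z-{\bf k}_z\rangle.
\end{equation}

\subsection{Choice of the cycles}\label{sec-cyc}

\begin{lemma}\label{PS}
At each level $d\in(0,\infty)$, the function $\Xi$ satisfies the Palais--Smale condition and has finitely many critical points. At each of them $w\in\Omega_j$, $v\in\Omega_k$, $v=\ol{S(w)}$, $w=\ol{S(v)}$, and $\U(w),\U(v)>0$. A finite $d_{jk}$ is a critical value.
\end{lemma}
\begin{proof}
The gradient is $2(\sigma_j(w)-v,\ \sigma_k(v)-w)$. Take a sequence along which it tends to zero and $\Xi\to d$. Then $|w-v|^2\ge d/2$ eventually, which forces $w\in\Omega_j$ and $v\in\Omega_k$. So $w$ is bounded.

If $v\to\infty$, then $k=0$ and $\sigma_0(v)\to0$. Hence $w\to0$, and $0$ is a charge of strength $c<T$, with $w\bar v\to c$. Then $\Xi=2(T-c)\log|v|+O(1)\to\infty$, a contradiction. So the sequence has a convergent subsequence.

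The critical points at level $d$ thus form a compact analytic set in the coordinates $(w,\bar v)$, and such a set is finite. At each of them $\nabla\U(w)\neq0$ and $\nabla\U(v)\ne0$, so $\U>0$ at both points. The last claim follows from the deformation lemma.
\end{proof}

Fix $j\ge1$ with $L_j<\infty$, and put $\lambda_k=L_j-L_k\le d_{jk}$. Call $k$ \emph{tight} if equality holds. There is at least one tight $k$, and every tight $k$ has $L_k<L_j$. We choose cycles $\Gamma_k$ homologous to $\gamma_j\times\gamma_k$, independent of $N$.

If $k$ is not tight, take $\Gamma_k=\Gamma_k'$ with $\Xi>\lambda_k$ on it. For $\lambda_k\le0$ we keep $\gamma_j\times\gamma_k$ itself.

If $k$ is tight, put $d=d_{jk}$. The deformation lemma and a subdivision give
\[
\Gamma_k=\Gamma_k'+\sum_p\Gamma_p .
\]
Here $\Xi>d$ on $\Gamma'_k$, the sum is over critical points $p=(w_p,v_p)$ at level $d$, and $\Gamma_p$ lies in a Milnor neighbourhood of $p$ inside an arbitrarily small ball $B_p$. If $\Gamma_p$ is homologous in $B_p$ to a chain in $\{\Xi>d\}$ with the same boundary, we absorb it into $\Gamma_k'$. By the definition of $d$, at least one $p$ remains.

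The point $w_p$ determines $v_p$ and $k$. So the balls $B_p$, for all tight $k$ together, project into disjoint small closed disks $D_p\subset\Omega_j$.

In $B_p$ use the coordinates $w$ and $s=\bar v$. Then
\[
\Xi=2\Re\phi,\qquad\phi(w,s)=\Phi(w)+\Psi(s)-ws,
\]
with $\Phi,\Psi$ holomorphic and $\Re\Psi(\bar v)=u(v)$. The critical points of $\phi_\xi=\phi-\xi w$ are given by
\[
w=\Psi'(s),\qquad\xi=\Phi'(\Psi'(s))-s .
\]
The last function of $s$ is nonconstant, because $p$ is isolated, and $\Psi'$ is nonconstant as well. Hence for small $\xi\ne0$ the critical points near $p$ are nondegenerate, have $\Psi''\ne0$, and have distinct coordinates $w_i(\xi)$. The critical values $\phi_i(\xi)$ have derivatives $-w_i(\xi)$, so their real parts are distinct for generic $\xi$.

The relative homology of a Milnor neighbourhood is generated by the Lefschetz thimbles of a morsification \cite[\S2.1]{AGV}. So there is $\delta>0$ such that, for all small $\xi\ne0$,
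\begin{equation}\label{thimble}
\Gamma_p\sim\sum_ir_i\tau_i+(\text{a chain on which }\Xi>d+\delta)\quad\text{in }B_p .
\end{equation}
Here $\tau_i$ is a $2$-disk on which $\Re\phi_\xi$ is smallest exactly at the $i$th critical point. The integers $r_i$ are not all zero, since $\Gamma_p$ was not absorbed. Letting $\xi\to0$ also shows that, for any $\epsilon>0$, the chain $\Gamma_p$ can be replaced by one on which $\Xi\ge d-\epsilon$.

\subsection{The lower bound}

For $z$ outside the disks $D_p$ define the holomorphic function
\begin{equation}\label{G}
G(z):=e^{NL_j/2}\,\frac N{4\pi}\sum_p\int_{\Gamma_p}\Theta[{\bf k}^j_z,\psi_{k(p)}],
\end{equation}
where $k(p)$ is the tight index to which $p$ belongs.

\begin{prop}\label{lower}
If $L_j<\infty$, then $e^{NL_j/2}\chi_je^{Nu}$ is flat in every component of $\Omega_j$. So is $Ge^{-Nu}$ when $j\ge1$, and so is $\psi e^{-Nu}$ when $j=0$.
\end{prop}
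\begin{proof}
For $j=0$, apply Lemma \ref{hopf} with $\eta=\psi_0$ and $G=\psi$. Its hypotheses follow from Lemma \ref{outer}, $u\le u_0$, and \eqref{upper}.

Let $j\ge1$, and assume the result for all $k$ with $L_k<L_j$. We check the hypotheses of Lemma \ref{hopf} for $\eta=e^{NL_j/2}\psi_j$ and the function \eqref{G}. By \eqref{upper}, \eqref{chiz} and the last sentence of Section \ref{sec-cyc}, $Ge^{-Nu_j}$ is tame.

To check (b), evaluate the second formula in \eqref{kern} on the cycles $\Gamma_k$. The integrals over $\Gamma_k'$ are negligible compared with $e^{N(|z|^2-L_j)/2}$, because $L_k+\Xi>L_j$ there. So are the integrals of $\Theta[{\bf k}_z,\psi_k]$ over $\Gamma_p$: they gain a factor $e^{-N\U(w)/2}$, and $\Xi+\U(w)>d$ in the small ball $B_p$. What remains is $e^{-NL_j/2}G$.

Finally, fix $p$, and suppose that $Ge^{-Nu}$ is negligible, along a subsequence, in the component containing $w_p$. Integrate $G(z)e^{N(\xi z-\Phi(z))}$ over a circle around $D_p$. Only the pole of $\chi_z(w)$ at $z=w$ contributes, and the result is
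\[
\frac{{\rm i}N}{2\pi}\,e^{NL_j/2}\int_{\Gamma_p}e^{N(\xi w-\Phi(w))}\,\d w\wedge\ol{\omega_w[\psi_k]}.
\]
By the induction hypothesis, $e^{NL_k/2}\,\ol{\chi_k(\bar s)}\,e^{N\Psi(s)}$ is a flat holomorphic function $b(s)$ plus a negligible error. This error and the $\d v$ term gain a fixed exponential factor, because $\U(v_p)>0$ and $B_p$ is small. Hence there is $\delta_1>0$ such that, for all small $\xi$ and along the subsequence,
\begin{equation}\label{Ismall}
I(\xi):=\int_{\Gamma_p}e^{-N\phi_\xi}\,b(s)\,\d w\wedge\d s=O\big(e^{-N(d/2+\delta_1)}\big).
\end{equation}

Choose a small generic $\xi_0$. In \eqref{thimble} take the index $i$ with $r_i\ne0$ and smallest $\Re\phi_i(\xi_0)$. For $\xi$ near $\xi_0$, everything except a small piece of $\tau_i$ contributes exponentially less than $|e^{-N\phi_i(\xi)}|$. That piece may be replaced by a fibred disk. In it, $w$ runs over a steepest ascent arc of $\Re(\Phi-\Psi^*-\xi_0w)$, and $s$ runs over a steepest ascent arc of $\Re(\Psi(s)-ws)$ through the point where $\Psi'(s)=w$.

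Apply Lemma \ref{laplace} first in $s$, with phase $\Psi$, and then in $w$, with phase $\Phi-\Psi^*$. Both phases are nondegenerate, since $\Psi''\neq0$ and $\Phi''\Psi''\ne1$. We find that $e^{N\phi_i(\xi)}I(\xi)$ is flat near $\xi_0$. As $\Re\phi_i(\xi_0)\to d/2$ when $\xi_0\to0$, this contradicts \eqref{Ismall}. So (a) holds, and Lemma \ref{hopf} completes the induction.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm1}}\label{sec-end}

Let $U$ be any limit of $\frac1N\log|\psi|$, and put $E=|z|^2-2U$. By Proposition \ref{lower}, $E=\U$ in $\Omega_0$.

\paragraph{In the droplet:}
Let $z_0\in{\rm int}\,K\setminus\B$. For each $k$ with $L_k<\infty$, \eqref{onepass} and Proposition \ref{lower} show that $\psi_k$ is a flat function times $e^{N(|z|^2-L_k-H^k_z(w(z)))/2}$ near $z_0$. These exponents are distinct at $z_0$, so one term of \eqref{dec} dominates. Thus $E(z_0)=\min_k(L_k+E_k(z_0))$. In a hole with $L_j=\infty$ the same argument applies, with the minimum over $k\ne j$.

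\paragraph{In a hole with $L_j<\infty$:}
Choose smooth $3$-chains $C_k$ in $\{\Xi_{jk}>0\}$ with $\partial C_k=\gamma_j\times\gamma_k-\Gamma_k$, taking $C_k=0$ if $\lambda_k\le0$. Let $z_0\in\Omega_j$ lie outside $\B$ and the disks $D_p$, and suppose that $\{w=z_0\}$ is transversal to all faces of these chains. By Sard's theorem, and because the disks can be taken arbitrarily small, this covers almost every $z_0$.

The slice $c_k=C_k\cap\{w=z_0\}$ is a $1$-chain in the $v$-plane. On it $H^k_{z_0}>\U(z_0)$. Its boundary lies on $\Gamma_k'$, so there $H^k_{z_0}>\lambda_k+\U(z_0)$.

Apply Stokes' theorem to the first formula in \eqref{kern}, taking the residue on $\{w=z\}$. For $z$ near $z_0$,
\begin{equation}\label{hole}
\psi(z)=e^{-NL_j/2}G(z)+\sum_k\frac{\pm N}{2\pi{\rm i}}\int_{c_k}\ol{\omega_z[\psi_k]}+e^{N(u(z)-L_j/2)}\cdot(\text{negligible}).
\end{equation}
The last term contains the integrals over $\Gamma_k'$, where $|z-w|^{-1}$ is integrable by transversality. It also contains the motion of the endpoints of the slice with $z$.

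For $\lambda_k>0$, the number $\lambda_k+\U(z_0)$ is a regular value of $H^k_{z_0}$. Otherwise two branches would agree at $z_0\notin\B$, hence identically. Comparing gradients, we would get a curve of critical points of $\Xi_{jk}$ at level $\lambda_k$, contrary to Lemma \ref{PS}.

Apply Lemma \ref{morse} to $c_k$ at this level. In case (a) the integral joins the last term of \eqref{hole}. In case (b) it selects a saddle $v_k$ with
\[
L_k+H^k_{z_0}(v_k)<L_j+\U(z_0),
\]
and the size of the integral is given by \eqref{saddle} with a flat factor. These values are distinct for different $k$. Since $Ge^{-Nu}$ is flat, we obtain the rule:
\begin{quote}
$E(z_0)$ is the smallest of $L_j+\U(z_0)$ and the selected values $L_k+H^k_{z_0}(v_k)$.
\end{quote}

None of these choices depends on $N$ or on the subsequence. So $U$ is unique, and $E$ equals a branch almost everywhere. The statements on the zeros follow as in the case $J=0$. \qed

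\section{Proof of Theorem \ref{thm3}}\label{sec6}

We place a weak charge at the origin and all the others far away. A non-integer exponent at the origin creates a branch cut. We arrange for this cut to cross a valley joining two of the distant charges.

\begin{lemma}\label{hook}
There exist $x_0>0$ and a function
\[
h(w)=\log|w|+\sum_lc_l\log|w-b_l|+{\rm const},
\]
with distinct $b_l\ne0$ and rational $c_l>0$, for which the following holds. There are bounded open sets $\Lambda_0,\Lambda_1\ni0$, with piecewise analytic boundaries and no $b_l$ in their closures, and a path $\varsigma$ from $b_1$ to $b_2$ outside $\ol{\Lambda_1}$, such that
\begin{itemize}
\item[(a)] $h\ge x_0/4$ on $\partial\Lambda_0$, and $h-x_0\Re w\ge x_0/4$ on $\partial\Lambda_1$;
\item[(b)] $h-x_0\Re w\le-x_0/2$ on $\varsigma$;
\item[(c)] $\R_-\cap\Lambda_1\subset\Lambda_0$, and $\varsigma$ meets $\R_-$ once, transversally, at a point of $\Lambda_0$.
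\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal T$ be the $\frac14$-neighbourhood of the hook-shaped polygonal line
\[
0\to3\to3+2{\rm i}\to-\infty+2{\rm i}.
\]
For large $R$, let $D$ be the disk $|w|<2R$ slit along $\partial\mathcal T$, except that the part of the upper wall $\Im w=\frac94$ with $\Re w<-R$ is not removed. Then $D$ is simply connected, and $0$ lies at the closed end of a tube that opens far to the left. Let $\mathcal G$ be the Green function of $D$ with pole at $0$.

The crosscut $I=D\cap\{\Re w=-R/2,\ \Im w>\frac94\}$ cuts off a domain $D_1\ni0$ in which $\Re w\le\frac{13}4$. The rest of $D$ contains the polygonal path
\[
\varsigma_0:\quad2+{\rm i}\to-1+{\rm i}\to-1-{\rm i}\to2-{\rm i},
\]
and also the sector $10<|w|<2R$, $|\arg w|<\frac\pi2+\frac14$. With $\alpha=\pi/(\pi+\frac12)<1$ and constants independent of $R$,
\[
\max_I\mathcal G\le C\,\mathcal G(R)\le C'R^\alpha\,\mathcal G(20)\le C''R^\alpha\min_{\varsigma_0}\mathcal G .
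\]
The first step is Carleson's boundary estimate together with Harnack's inequality, at scale $R$. The second is Harnack's inequality after mapping the sector onto a half-annulus by $w^\alpha$. The third is Harnack's inequality at scale $1$.

Put $x_0=\frac16\min_{\varsigma_0}\mathcal G$, and fix $R$ so large that $\mathcal G<x_0R/2$ on $I$. Define
\[
h_0=4x_0-\mathcal G,\qquad\Lambda_0=\{\mathcal G>\tfrac72x_0\},\qquad\Lambda_1=\{w\in D_1:\ \mathcal G>(\tfrac72-\Re w)x_0\}.
\]
Then $\ol{\Lambda_1}\subset D_1$, and $h_0$ satisfies (a) with $x_0/2$ in place of $x_0/4$.

Extend $\varsigma_0$ vertically upward from both ends until $\mathcal G$ first equals $3x_0$. This happens before the slit is reached. Call the resulting path $\varsigma$ and its ends $b_1,b_2$. They lie outside $\ol{\Lambda_0}$. On $\varsigma$ we have $h_0-x_0\Re w\le-x_0$, and (c) holds.

Finally, $-\mathcal G=\log|wq_0(w)|$ with $q_0$ holomorphic and zero-free in $D$. By Runge's theorem, approximate $q_0$ by a polynomial $q$ on $\ol{\Lambda_0}\cup\ol{\Lambda_1}\cup\varsigma$. For small rational $\epsilon>0$, the function
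\[
h=4x_0+\log|wq(w)|+\epsilon\log|(w-b_1)(w-b_2)|
\]
has all the required properties.
\end{proof}

\paragraph{The potential:}
Let $e$ be a large multiple of the denominators of the $c_l$, and put $c=1/(2e)$; to avoid confusion with the exponential we write $e={\sf e}$ from now on. Take $t=1$, $N=n$, and
\[
Q(z)=|z|^2-2c\log|z|-2\sum_lc_l\log|z-Mb_l|,
\]
where $M$ is large, depending on $c$. Let $n$ run through the multiples of ${\sf e}$. Then all exponents are integers except $m=nc$, which is alternately an integer and a half-integer.

As $M\to\infty$, the function $Q-{\rm const}$ converges locally uniformly to $|z|^2-2c\log|z|$, and it stays above $|z|^2-C\log(2+|z|)$. So $K$ stays in a fixed disk. Consequently
\begin{equation}\label{uM}
u(Mw)=C_M+h(w)+c\log|w|+o(1),\qquad C_M=O(\log M),
\end{equation}
locally uniformly for $w\neq0$.

Let $z$ range over a small neighbourhood of $x_0/M$, and put
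\[
\tilde H(w)=u(w)-\Re(\bar zw)-C_M .
\]
This is an increasing affine function of $H^*_z$. Let $C=M\big(\R_-\cap\Lambda_0\setminus\Lambda_1\big)$, a finite union of segments. For $c$ small and $M$ large, Lemma \ref{hook} and \eqref{uM} give
\begin{equation}\label{levels}
\begin{gathered}
u-C_M>x_0/8\ \text{ on }M\partial\Lambda_0,\qquad\tilde H>x_0/8\ \text{ on }M\partial\Lambda_1\cup\partial C,\\
\tilde H<-x_0/4\ \text{ on }M\varsigma .
\end{gathered}
\end{equation}

\paragraph{The contribution of the cut:}
Let
\[
{\mathcal E}(x)=\sum_{i\ge0}\frac{x^{m+i}}{\Gamma(m+i+1)}=\frac1{\Gamma(m)}\int_0^xy^{m-1}e^{x-y}\,\d y .
\]
Then $|{\mathcal E}(x)|\le e^{|x|}$. For $m\ge1$, $0<\epsilon\le1$ and $|\arg x|\le3\pi/2$ we also have
\begin{equation}\label{ML}
|{\mathcal E}(x)-e^x|\le1+\epsilon^{-m}e^{\epsilon|x|}.
\end{equation}
For $\Re x\le0$ this follows from $|{\mathcal E}(x)|\le|x|^m/\Gamma(m+1)$. For $\Re x\ge0$ it follows from $e^x-{\mathcal E}(x)=\frac1{\Gamma(m)}\int_0^\infty(x+y)^{m-1}e^{-y}\d y$.

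The powers $w^{m+i}$ are orthogonal, so
\[
\ol{\psi(z)}=\frac N\pi\int_\C{\mathcal E}(N\bar zw)\,\ol{\psi(w)}\,e^{-N|w|^2}\d A(w).
\]
By \eqref{fock}, the part outside $M\Lambda_0$ is $O(e^{-c'NM^2})$ for some $c'>0$, hence $O(e^{-NC_M})$. The product ${\mathcal E}(N\bar zw)\chi(w)$ is single-valued and regular at $0$. So Stokes' theorem turns the remaining part into
\[
\frac N{2\pi{\rm i}}\oint_{M\partial\Lambda_0}{\mathcal E}(N\bar zw)\chi(w)\,\d w .
\]

Cut the plane along $\R_-$. On this contour $|\bar zw|$ is bounded independently of $c$ and $M$. Choosing $\epsilon$ small and then $c$ small, we make the right side of \eqref{ML} less than $e^{Nx_0/16}$. By \eqref{chibound} and \eqref{levels}, we may therefore replace the integrand by $\omega_z[\psi]$, with error $O(e^{-NC_M})$.

Now move the contour to $M\partial\Lambda_1$, where the integral is $O(e^{-NC_M})$ by \eqref{ombound} and \eqref{levels}. Across the cut, $\omega_z$ is multiplied by $e^{2\pi{\rm i}m}=\pm1$. This leaves
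\begin{equation}\label{cut}
\ol{\psi(z)}=\pm\frac N{2\pi{\rm i}}\big(1-e^{2\pi{\rm i}m}\big)\int_C\omega_z[\psi]+O(e^{-NC_M}).
\end{equation}
For integer $m$, every limit of $\frac1N\log|\psi|$ is thus at most $-C_M$ near $x_0/M$.

\paragraph{Half-integer $m$:}
Fix $z_0\notin\B$ near $x_0/M$, where $\B$ is given by Lemma \ref{branches} with all constants zero. By \eqref{levels}, the components of $\{\tilde H<x_0/8\}$ that meet $C$ lie outside $M\Lambda_1$. So they lie in the unbounded component of $\Omega$ and contain neither $0$ nor $z_0$. They are simply connected by the maximum principle, so $\omega_z$ has a single-valued branch on each. With respect to these branches, $C$ is a chain with multiplicities $\pm1$.

Apply Lemma \ref{morse} at a regular level of $\tilde H$ between $0$ and $x_0/8$. By Lemma \ref{hook}(c), the chain has intersection number $\pm1$ with the path $M\varsigma$. This path joins two charges, so every homologous chain meets it. Hence case (b) occurs, at a saddle where $\tilde H<-x_0/4$.

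By Lemma \ref{outer}, \eqref{saddle} and \eqref{cut}, every limit of $\frac1N\log|\psi|$ along the half-integer subsequence exceeds $-C_M+x_0/4$ near $z_0$.

So the two subsequences have different limits. These agree near infinity by Lemma \ref{outer}, so they have different Laplacians. The zero counting measures therefore do not converge. \qed

\appendix
\section{Proof of Lemma \ref{apriori}}\label{appA}

The function $p=u_j-\sum_{a_l\in A_j}c_l\log|\zeta-a_l|$ is continuous and subharmonic in $\C$, and harmonic in $\Omega_j$. If $\Omega_j$ is unbounded, then $p=t'\log|\zeta|+O(1)$ at infinity, with $t'=t+\sum_{a_l\notin A_j}c_l$.

Let $f=W_jq$ have norm one. Off $\Omega_j$ the upper bound is \eqref{fock}. In particular $\frac1N\log|q|\le p+o(1)$ on $\partial\Omega_j$. The maximum principle extends this to $\Omega_j$, locally uniformly. In the unbounded component one adds $o(1)$ times the Green function, using $\deg q\le Nt'+o(N)$. This is the Bernstein--Walsh bound, and it applies to $\psi$ as well.

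For the lower bound fix $\epsilon>0$ and put $N'=(1-\epsilon)N$. H\"ormander's theorem \cite[Thm.~4.4.2]{Ho} says that, for subharmonic $\varphi$ on $\C$, the equation $\bar\partial v=v_0$ has a solution with
\[
\int|v|^2e^{-\varphi}(1+|\zeta|^2)^{-2}\d A\le\int|v_0|^2e^{-\varphi}\d A .
\]
Let $\theta$ be a cutoff equal to $1$ near $w$, supported where $|p-p(w)|<\epsilon$. Take $v_0=\bar\partial\theta$ and $\varphi=2N'p+\log|\zeta-w|^2$. Then $q=\theta-v$ is entire, $q(w)=1$, and
\[
\int|q|^2e^{-2N'p}(1+|\zeta|^2)^{-3}\d A\le C_\epsilon\,e^{-2N'(p(w)-\epsilon)} .
\]
In the unbounded case this forces $\deg q<N't'+2$, which is admissible for large $N$.

Since $2u_j\le|\zeta|^2$ and $0\le m_l-N'c_l\le C\epsilon N$, we have
\[
|W_j|^2e^{2N'p-N|\zeta|^2}(1+|\zeta|^2)^3\le e^{C'\epsilon N}
\]
on $\C$. So $f=W_jq$ belongs to $\F_j$, and $|f(w)|/\|f\|\ge e^{Nu_j(w)-C''\epsilon N}$. The constants are locally uniform in $w\notin A_j$. \qed

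\section{Proof of Lemma \ref{laplace}}\label{appB}

After affine changes of variable, and at negligible cost, we may assume that $w_0=\zeta_0=0$, $\phi=w^2/2+O(w^3)$ and $\tau=[-\epsilon_0,\epsilon_0]$. Moving the contour through the saddle shows that $\tilde b$ is tame, and that it is negligible if $b$ is.

Suppose that $\tilde b$ is negligible near $0$ along a subsequence. Take $\epsilon$ much smaller than $\epsilon_0$. Since $\Re\phi^*\le0$ on $[-{\rm i}\epsilon,{\rm i}\epsilon]$, the function
\[
\int_{-{\rm i}\epsilon}^{{\rm i}\epsilon}e^{N(\phi^*(\zeta)-\zeta x)}\,\tilde b(\zeta)\,\d\zeta=\int_\tau\frac{e^{{\rm i}\epsilon N(w-x)}-e^{-{\rm i}\epsilon N(w-x)}}{N(w-x)}\,e^{-N\phi(w)}b(w)\,\d w
\]
is negligible for $x$ near $0$.

On the broken line $-\epsilon_0\to\pm{\rm i}\epsilon\to\epsilon_0$ we have $\Re(\pm{\rm i}\epsilon w-\phi(w))<0$. Move the first term on the right to the upper line and the second to the lower line. Both integrals are then negligible for $x$ near $0$, and what remains is the residue $\frac{2\pi{\rm i}}Ne^{-N\phi(x)}b(x)$. So $b$ is negligible near $0$ along the subsequence, and it is not flat. \qed

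\end{document}
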